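# Global spherical shock waves and Landau's law of decay for the full Euler equations outside a ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the full (non-isentropic) compressible Euler equations outside a ball in $\mathbb R^3$ have a global entropy solution for all spherically symmetric data close to rest in a weighted BV norm. For compactly supported perturbations we prove Landau's law. The solution approaches an N-wave with fronts at $r-t\approx\pm A(\kappa\log t)^{1/2}$ and amplitude $A\,t^{-1}(\kappa\log t)^{-1/2}$, where $\kappa=(\gamma+1)/2$. If $A>0$, both fronts are true shocks. We give an explicit condition on the data ensuring $A>0$.

## 1. Introduction

Consider a polytropic gas with $\gamma>1$ in the region $r>1$. Write
$$\gamma p=\rho^\gamma e^{2\gamma S},\qquad E=\tfrac12\rho u^2+\frac p{\gamma-1},\qquad \tilde p=p-\frac1\gamma,\qquad \mu=\frac{\gamma-1}2,\qquad \kappa=\frac{\gamma+1}2 .$$
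Here $S$ is a positive multiple of the specific entropy. The rest state $\rho=1$, $u=S=0$ has sound speed $1$. Spherically symmetric flow obeys
$$f_t+g_r+\frac2r\,g_0=0,\qquad u|_{r=1}=0,\tag{1}$$
for the three triples
$$(f,g,g_0)=(\rho,\rho u,\rho u),\qquad(\rho u,\rho u^2+p,\rho u^2),\qquad(E,u(E+p),u(E+p)).$$
A superscript $\circ$ denotes initial data. An *entropy solution* is a bounded flow, continuous in $t$ with values in $L^1_{loc}$, for which
$$\iint\Big(f\varphi_t+g\varphi_r-\frac2r g_0\varphi\Big)dr\,dt+\int f^\circ\varphi(0,r)\,dr\tag{2}$$
vanishes for all $\varphi\in C_c^1([0,\infty)\times[1,\infty))$. For momentum we use only $\varphi$ vanishing at $r=1$. We also require (2) to be nonnegative when $\varphi\ge0$ and $(f,g,g_0)=-(\rho S,\rho uS,\rho uS)$.

### Previous results

**Global existence.** Makino, Mizohata and Ukai [18] treated isothermal gas outside a ball. For isentropic gas, compensated compactness gives large solutions outside a ball [4, 19], and also with the origin included [5, 6]. That method does not apply to the full system and gives no BV bound.

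For the full system, Godin [12] determined the lifespan of a class of small smooth solutions. Shocks have been constructed for a short time after they form [7, 21]. The global BV theory of Liu [17], Amadori–Gosse–Guerra [2] and Guerra–Marcellini–Schleper [14] needs a source that is small in $L^1$ and nonzero characteristic speeds. Both conditions fail for (1).

Recent global results concern special regimes, such as shock-free isentropic flows with a rarefactive $1/r$ tail [1], or a single shock driven by an expanding piston [22]. To my knowledge, global existence for (1) with general small data was open.

**Landau's law.** Landau [15] predicted in 1945 that a weak spherical disturbance ends up with two shocks, separated by a distance of order $(\log t)^{1/2}$ and of strength of order $t^{-1}(\log t)^{-1/2}$. See also Whitham [20].

The best rigorous result I know is due to Ginsberg and Rodnianski [10]. They need no symmetry and no obstacle. However, they use the isentropic irrotational model, and their data are posed at a large time, already close to a two-shock N-wave. They leave open the emergence of this profile from general data.

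### New results

For a flow $U$ with $S(\infty)=0$, set
$$\|U\|=|u(1+)|+\sup|r\tilde p|+\operatorname{TV}(r\tilde p)+\int_1^\infty\frac{|d(r^2u)|}{r}+\int_1^\infty r^2|dS| .$$
This controls $r|u|+r|\tilde p|+r^2|S|$. For perturbations supported in a fixed bounded set, it is equivalent to the BV norm.

**Theorem 1.** There are $\epsilon_0,C>0$, depending only on $\gamma$, with the following property. If $\|U^\circ\|\le\epsilon\le\epsilon_0$, then (1) has a global entropy solution with $\|U(t)\|\le C\epsilon$ for all $t\ge0$.

**Theorem 2.** Suppose in addition that $U^\circ$ is the rest state for $r\ge R$. Put $\tau=\kappa\log t$. For the solution constructed below there are $A\ge0$ and radii $r_-(t)<t<r_+(t)$ such that, for all large $t$:

**(a)** $r_\pm(t)=t\pm A\sqrt\tau+O(\tau^{2/5})$.

**(b)** With $N(t,r)=\dfrac{r-t}{t\tau}\,\mathbf 1_{\{r_-(t)<r<r_+(t)\}}$,
$$\|u(t)-N(t)\|_{L^\infty(1,\infty)}+\|\tilde p(t)-N(t)\|_{L^\infty(1,\infty)}=O(t^{-1}\tau^{-3/5}).$$
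In particular, $t\sqrt\tau\,\|u(t)\|_{L^\infty}\to A$.

**(c)** If $A>0$, then $r_\pm$ are locally Lipschitz shock curves. Across each, $u$ and $p$ drop by $(A+o(1))/(t\sqrt\tau)$. All other jumps of $u$ and $p$ are $O(t^{-1}\tau^{-3/5})$.

**(d)** $\displaystyle A^2\ge\max_{1\le x\le R}\int_x^R\big(r\,\tilde p^\circ(r)+x\,u^\circ(r)\big)\,dr-C_R\,\epsilon^2 .$

For example, take a weak explosion: gas at rest whose overpressure is a small multiple of a fixed nonnegative, nonzero, compactly supported BV function. By (d), it produces Landau's two shocks.

The constant $A$ can vanish, as it does for gas in equilibrium. We do not address uniqueness, nonsymmetric flows, or flows containing the origin.

### Method

The key idea of [14], building on [17, 2], is to regard a source as a family of stationary waves. A moving wave crosses each of them only once, so only the $L^1$ mass of the source matters.

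The coefficient $2/r$ has infinite mass. We measure waves in variables for which its linear effect cancels, leaving an effective source of density $O(\epsilon r^{-2})$. The interaction potential with this density then appears as the terms $\pm1/r$ in our weights.

Three further ingredients are needed. A mean-zero correction to Glimm's scheme preserves the cancellation. A nonlinear choice of pressure variable removes the leading reflection of outgoing waves. Backward characteristics, in the spirit of Glimm–Lax and Dafermos (see [8]), then give the N-wave and its shocks.

Throughout, $\langle x\rangle=(1+x^2)^{1/2}$, and $[\,\cdot\,]$ means right value minus left value.

## 2. Variables and planar waves

Define $z$ near $0$ by
$$(\gamma p)^{\mu/\gamma}=1+\mu\ell(z),\qquad \ell(z)=z+\nu z^2,\qquad \nu=-\kappa/4 .$$
Then $\tilde p=z+O(z^2)$, and the sound speed is $c=e^S(1+\mu\ell)$. Put
$$H=(1+\mu\ell)\ell'=1+(\mu+2\nu)z+O(z^2).$$
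For smooth flows, (1) reads
$$z_t+uz_r+\frac{1+\mu\ell}{\ell'}\Big(u_r+\frac{2u}r\Big)=0,\qquad u_t+uu_r+e^{2S}Hz_r=0,\qquad S_t+uS_r=0 .$$
Let $U=(z,u,S)$ and $W=(P,M,S)=(rz,r^2u,S)$. To *read $W$ at radius $r$* means to form $U=(P/r,M/r^2,S)$. In these variables,
$$W_t+\mathsf A(r,W)W_r=G(r,W),\qquad G=\big(uz,\ r(2u^2+e^{2S}Hz),\ 0\big),\tag{3}$$
for a matrix $\mathsf A$. Replacing $r\tilde p$ by $P$ changes a small norm $\|U\|$ by at most a constant factor.

The linearization of (3) is $P_t+M_r/r=0$, $M_t+rP_r=P$. For this system, a jump with $[M]=\pm r[P]$ travels at speed $\pm1$ with constant $[P]$ and generates no other waves. This is the cancellation we use.

We need two classical facts about the planar Euler equations near $U=0$; see [11, 3, 8].

**(P1)** A small Riemann problem has a unique small solution, or *fan*, consisting of a 1-wave, a contact and a 3-wave. It satisfies the entropy inequality and Lax's shock inequalities.

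A contact has speed $u$, satisfies $[z]=[u]=0$, and has parameter $s=[S]$. The 1- and 3-waves are called *acoustic*, and we give them the signs $\iota=-1$ and $\iota=1$ respectively. They have characteristic speed $u+\iota c$ and parameter $s=[z]$, and they are shocks when $\iota s<0$. With $(z,S)$ taken on the left,
$$[u]=\iota e^S[\ell]+(\iota s)_-^3\,Z_\iota(z,S,s),\qquad [S]=(\iota s)_-^3\,\tilde Z_\iota(z,S,s),\tag{4}$$
where $Z_\iota,\tilde Z_\iota$ are smooth. A shock speed equals the mean of the two characteristic speeds up to $O(s^2)$. The parameters are $C^2$ functions of the Riemann data.

**(P2)** Two waves *approach* if the left one has the larger family index, or if they belong to the same acoustic family and at least one is a shock. When two consecutive fans are replaced by one, the parameters of each family add, up to an error bounded by $C$ times a sum over approaching pairs. A pair contributes $|ss'|$ if the families differ, and $|ss'|(|s|+|s'|)$ if they agree.

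## 3. The scheme

We modify Glimm's scheme [11], using frozen coefficients and source splitting as in [9]. Let $h$ be small, and set $\Delta=h/4$, $t_n=n\Delta$ and $r_j=1+jh$. Let $\theta_0,\theta_1,\dots$ be independent and uniform on $(0,1)$. The symbol $\mathbb E$ denotes expectation over the current $\theta_n$, given the earlier ones.

At time $t_n$, the approximation $W^h$ equals a constant $W_j$ on the cell $(r_j,r_{j+1})$. Initially $W_j=W^\circ(r_j+)$.

**Fans.** At each node $r_j$ with $j\ge1$, solve the planar Riemann problem between $W_{j-1}$ and $W_j$, both read at $r_j$. At $r_0=1$, use a single 3-wave joining a wall state $W_{-1}=(b,0,S_{-1})$ to $W_0$. This state exists and is unique by (4) and the implicit function theorem.

Convert each fan back to $W$ using its frozen radius $r_j$. All speeds are less than $2$ in modulus, so this defines $W^h$ for $t_n\le t<t_{n+1}$.

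The *strength* of a wave at $r_j$ is $\sigma=[P]$ if it is acoustic, and $\sigma=r_j^2[S]$ if it is a contact.

**Sampling.** Set $\tilde W_j=W^h(t_{n+1}-,r_j+\theta_nh)$. The sample points cut the waves into *pieces*; only rarefactions are actually split. A piece *arrives* at node $j$ if it lies between the sample points of cells $j-1$ and $j$. For $j=0$, the wall replaces the left sample point. The pieces arriving at a node form at most two consecutive fans.

Each piece has a displacement $d\in\{-h,0,h\}$ and a speed $\bar\lambda$. For a rarefaction piece, $\bar\lambda$ is the average characteristic speed with respect to $dP$. A wave element of speed $\lambda$ moves by $h\operatorname{sgn}\lambda$ with probability $|\lambda|\Delta/h$, and otherwise stays. Hence, for each wave,
$$\mathbb E\sum_{\text{its pieces}}\sigma\,(d-\bar\lambda\Delta)=0.\tag{5}$$

**Update.** Set
$$W_j^{\rm new}=\tilde W_j+\Delta\,G(r_j,\tilde W_j)+(0,\zeta_j,0),\qquad \zeta_j=\sum\iota e^{S}\sigma\,(d-\bar\lambda\Delta).\tag{6}$$
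The sum runs over the acoustic pieces arriving at nodes $0,\dots,j$, and $S$ is taken on the left of the piece. The correction $\zeta_j$ compensates for a wave moving by $d$ instead of $\bar\lambda\Delta$.

**Basic bounds.** We perform a step only when $V:=|b|+\sum|\sigma|\le8C_0\epsilon$, where $C_0=C_0(\gamma)$ is fixed in Section 5.

Let $\Sigma(r)$ be $|b|$ plus the total absolute acoustic strength at nodes $\le r$. Let $a_j$ be the supremum of $|z|+|u|$ over the fans at nodes $j-1,j,j+1$, read at radii within $h$ of $r_j$. Let $Y$ be the supremum of $|M-rP|$ over the same states and radii, and over all $j$.

Sum the jumps of $P$ and $M$ from the wall, and those of $S$ from infinity. By (4), in these fans
$$a_j\le\frac{C\,\Sigma(r_j+h)}{r_j}\le\frac{C\epsilon}{r_j},\qquad |S|\le\frac{C\epsilon}{r_j^2}.\tag{7}$$
Also $|\zeta_j|\le Ch\epsilon$. The new Riemann data are therefore $O(\epsilon)$, and the new fans exist.

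## 4. The error in one step

At node $0$ we first use a provisional full fan, joining $W_{-1}+\Delta G(1,W_{-1})$ to $W_0^{\rm new}$. For each $j\ge0$ define:

- $e_{ij}$: the new strength of family $i$, minus the sum of the arriving strengths of that family;
- $m_{ij}$: the total absolute strength of the arriving $i$-pieces;
- $I_j$: the sum of $|\sigma\sigma'|$ over approaching pairs of arriving pieces;
- $I_j'$: the part of $I_j$ due to pairs containing a 1-piece.

**Lemma 1.** Put $r=r_j$, $a=a_j$ and $\beta_j=ha\,m_{2j}/r^2+h^2a^2/r$. Then
$$|e_{1j}|+|e_{3j}|\le C\Big(\frac{I_j}r+\frac{ha(m_{1j}+m_{3j})}r+\beta_j\Big),\tag{8}$$
$$|e_{2j}|\le C\Big(I_j+\frac{ha(m_{1j}+m_{3j})}r+\beta_j+\sum_{\text{arriving contacts}}\frac{|\sigma d|}r\Big),\tag{9}$$
$$|e_{1j}|\le C\Big(I_j'+\frac{I_j}{r^2}+\frac{ha\,m_{1j}}r+\frac{h(Y+\epsilon)m_{3j}}{r^3}+\beta_j\Big).\tag{10}$$

*Proof.* The arriving pieces form a chain of at most six waves from $\tilde W_{j-1}$ to $\tilde W_j$, where $\tilde W_{-1}=W_{-1}$. Update each state $W$ of the chain by adding $\Delta G(r,W)$ and the corresponding partial sum in (6). We estimate the *defect* by which each updated piece fails to be an exact wave at radius $r$. All states are read at $r$.

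*Acoustic pieces.* A piece coming from $r'=r-d$ has $|\sigma|\le Cra$. By (4),
$$[M]=\iota e^S\big(r'\sigma+\nu[P^2]\big)+\frac{(\iota\sigma)_-^3}{r'}Z_\iota,\qquad [S]=\frac{(\iota\sigma)_-^3}{r'^3}\tilde Z_\iota .$$
Its updated strength is
$$\hat\sigma=\sigma+\Delta[uz]=\sigma\big(1+O(ha/r)\big),$$
which has the same sign as $\sigma$. Now replace $r'$ by $r$, and the values of $P$ by their updated values. The formula for $[S]$ changes by $O(ha^2|\sigma|/r^2)$. The formula for $[M]$ changes by
$$\iota e^S(d\sigma+r\Delta[uz])+O(ha^2|\sigma|).$$
By (6), the actual change in $[M]$ is
$$\Delta r[2u^2+e^{2S}Hz]+\iota e^S\sigma(d-\bar\lambda\Delta).$$
The terms containing $d$ cancel. The defect in $M$ is therefore $\Delta\Gamma+O(ha^2|\sigma|)$, where
$$\Gamma=r[2u^2+e^{2S}Hz]-\iota e^S\big(r[uz]+\bar\lambda\sigma\big).$$
Since $\bar\lambda=\iota e^S+O(a)$, the linear terms cancel too, and $\Gamma=O(a|\sigma|)$.

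For a 3-piece we expand further. Put $y=(Y+\epsilon)/r^2$. Then $|u-z|+|S|+a^2+a/r\le Cy$. By (P1),
$$r[u^2]=r[z^2]+O(y|\sigma|),\qquad r[uz]=r[z^2]+O(y|\sigma|),$$
$$r[e^{2S}Hz]=r[z+(\mu+2\nu)z^2]+O(y|\sigma|),\qquad \bar\lambda\sigma=r[z+\tfrac\kappa2z^2]+O(y|\sigma|).$$
Thus $\Gamma=(\frac\kappa2+2\nu)\,r[z^2]+O(y|\sigma|)=O(y|\sigma|)$, by the choice of $\nu$.

In the variables $U$, the defect of an acoustic piece is consequently $O(ha|\sigma|/r^2)$. For a 3-piece it is also $O(hy|\sigma|/r^2)$.

*Contacts.* After the update, $[P]=0$, $[S]$ is unchanged, and $[M]=\Delta r[e^{2S}]Hz$. The defect in $U$ is $O(ha|\sigma|/r^3)$. The strength changes by $O(|\sigma d|/r)$, because of its factor $r^2$.

*The left end.* For $j\ge1$, the left end of the updated chain differs from $W_{j-1}^{\rm new}$ by
$$\Delta\big(G(r_j,\tilde W_{j-1})-G(r_{j-1},\tilde W_{j-1})\big).$$
At fixed $W$ we have $\partial_rG=(O(a^2/r),O(a^2),0)$. This defect is therefore $O(h^2a^2/r^2)$ in $U$.

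*Conclusion.* Let $\delta$ be the total size of these defects in $U$, and $\delta_S$ that of their $S$-components. Only acoustic pieces contribute to $\delta_S$, so $r^2\delta_S\le Cha^2(m_{1j}+m_{3j})$.

Start from the true new left state and form the exact chain with the updated parameters. Its right end differs from the true one by $O(\delta)$. Hence the acoustic strengths of the two Riemann solutions differ by $O(r\delta)$.

All acoustic parameters involved are $O(\epsilon/r)$. By (4), their entropy jumps have Lipschitz constant $O(r^{-2})$ in the parameter and the left state. The two contact parameters therefore differ by $O(\delta_S+r^{-2}\delta)$, and the contact strengths by $O(r^2\delta_S+\delta)$.

Finally, apply (P2) to the exact chain. An approaching 1–3 pair contributes $O(|\sigma\sigma'|/r)$ to the acoustic strengths. Every other approaching pair contributes $O(|\sigma\sigma'|/r^2)$. Each contributes $O(|\sigma\sigma'|)$ to the contact strength. The change $\hat\sigma-\sigma$ enters only the error of its own family. Adding these bounds gives (8)–(10). ∎

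**The wall.** Let $(s_1,s_2,s_3)$ be the provisional fan at node $0$. Its left state has $z=b$ and velocity $v=\Delta b(1+O(\epsilon))$.

The new wall value $b^{\rm new}$ and wall wave $\sigma^{\rm new}$ are $C^2$ functions of this state and fan. They equal $b$ and $s_3$ whenever $v=s_1=0$. Linearizing (4) gives
$$\sigma^{\rm new}=s_3-s_1+v+O(\epsilon)(|s_1|+|v|),\qquad b^{\rm new}=b+2s_1-v+O(\epsilon)(|s_1|+|v|).$$
For small $\epsilon$, therefore,
$$|\sigma^{\rm new}-s_3|\le1.1(|s_1|+\Delta|b|),\qquad |b^{\rm new}|\le(1-0.9\Delta)|b|+2.1|s_1|.\tag{11}$$

## 5. Two Glimm functionals

Give a wave of family $i$ at radius $r$ the weight $w_i$, where
$$w_1=(20-1/r)\chi_1,\qquad w_2=\chi_2,\qquad w_3=(1+1/r)\chi_3 .$$
With $T=t+100$, we use two choices of the factors $\chi$:

- **(I)** $\chi_1=\chi_2=\chi_3=\chi_b=1$.
- **(II)** $\chi_1=(T+r)^2$, $\chi_2=0$, $\chi_3=\langle T-r\rangle^2$, $\chi_b=T^2$.

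Choice (II) is used only for compactly supported perturbations, and only while $hT\le\epsilon$. Define
$$F=4\chi_b|b|+\sum_\alpha w_\alpha|\sigma_\alpha|+K\sum_{\{\alpha,\beta\}\text{ approaching}}(w_\alpha+w_\beta)|\sigma_\alpha\sigma_\beta|,$$
$$D=\chi_b|b|+\sum_{\alpha\text{ acoustic}}\frac{\chi_\alpha|\sigma_\alpha|}{r_\alpha^2}.$$
We take $K$ large and then $\epsilon$ small, so that $K\epsilon$ is small. Until $K$ is fixed, constants do not depend on it.

Put $I=\sum I_j$ and $e=\sum|e_{ij}|$. Let $I^w$ and $e^w$ be the same sums with weights $w_\alpha+w_\beta$ and $w_i$ respectively, evaluated at the arrival node and the new time.

**Lemma 2.** In case (I),
$$\mathbb E[F^{\rm new}-F]\le-\frac\Delta8D-\mathbb E\big[|s_1|+KI^w\big]+2\,\mathbb Ee^w+CKF\,\mathbb E\big[e+|s_1|+\Delta|b|\big].\tag{12}$$
In case (II) the same holds with the additional term $C\epsilon\Delta F/T$ on the right.

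*Proof.* We pass to the new configuration in three stages.

*Transport.* Move the pieces to their arrival nodes, keeping their order and strengths, and advance the time. The wave part of $F$ equals $\sum w_\alpha|\sigma_\alpha|(1+K\mathcal A_\alpha)$, where $\mathcal A_\alpha\le V$ is the total strength approaching $\alpha$. Each piece inherits $\mathcal A_\alpha$ from its wave, so only the weights change.

The factors $20-1/r$ and $1+1/r$ never increase along their respective waves. In expectation they decrease by at least $\Delta/(4r^2)$. Since each new $\chi$ is at least half the old one, this gives the acoustic part of $-\Delta D/8$.

In case (II), an element of speed $\lambda$ also has
$$\mathbb E[\chi_3^{\rm new}-\chi_3]=2(T-r)(1-\lambda)\Delta+O(h^2),\qquad \mathbb E[\chi_1^{\rm new}-\chi_1]=2(T+r)(1+\lambda)\Delta+O(h^2).$$
We have $|\lambda-\iota|\le C\epsilon/r$, $r\langle T-r\rangle\ge T/2$ and $h\le\epsilon/T$. So each expression is at most $C\epsilon\Delta\chi_i/T$. The term $4\chi_b|b|$ grows by at most $\Delta\chi_b|b|/8$.

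*Interaction.* First add the strengths of each family at each node. This does not increase the linear sum. It does not increase the quadratic terms between different nodes either, since the shock part and the rarefaction part of a strength are both subadditive. It removes the pairs within each node, lowering $F$ by $KI^w$.

Then add the errors $e_{ij}$. This raises $F$ by at most $(1+CK\epsilon)e^w+CKFe$.

*Reflection.* Delete $s_1$ and $s_2$ at the wall and use (11). There $w_1\ge19\chi_b$ and $w_3\le2\chi_b$. The change in $F$ is at most
$$\chi_b\big\{(-19+2.5+8.4)|s_1|+(2.5-3.6)\Delta|b|\big\}+CK(F+e^w)(|s_1|+\Delta|b|).$$
Since $|s_1|+|b|\le C\epsilon$, the three stages together give (12). ∎

### The uniform bound

Consider case (I). Estimate (7) gives
$$a_j\le\frac{C\epsilon}{r_j},\qquad \frac{a_j}{r_j}\le CD,\qquad \sum_j\frac{ha_j}{r_j^2}\le CD.\tag{13}$$
For a contact, $\mathbb E|d|=|u|\Delta$. Summing (8) and (9) therefore yields
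$$\mathbb Ee\le C(\mathbb EI+\epsilon\Delta D).$$
Put $X=I+e+|s_1|+\Delta|b|$. If $K$ is large, $\epsilon$ is small and $F\le8C_0\epsilon$, then (12) gives
$$\mathbb E[F^{\rm new}-F]\le-2c_0\,\mathbb EX$$
for some $c_0=c_0(\gamma)>0$.

At the initial nodes, (P1) gives
$$|\sigma_1|+|\sigma_3|\le C(|[P]|+|[M]|/r_j),\qquad |\sigma_2|\le r_j^2|[S]|+C(|\sigma_1|+|\sigma_3|).$$
The wall terms are $O(\epsilon)$. Thus $F_0\le C_0\epsilon$, where $C_0$ depends only on $\gamma$ provided $K\epsilon\le1$. This fixes $C_0$.

Stop the scheme when $F_n$ first exceeds $8C_0\epsilon$; note that $V\le F$. The stopped process
$$F_n+c_0\sum_{m<n}(X_m+\mathbb EX_m)$$
is a nonnegative supermartingale. By the maximal inequality, with probability at least $7/8$ it never exceeds $8C_0\epsilon$. On that event the scheme never stops, and
$$\sup_nV_n+\sum_n(X_n+\mathbb EX_n)\le C\epsilon.\tag{14}$$

### Localization near the sound cone

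Write $\hat F,\hat D$ for the quantities in case (II). The scheme preserves $P(\infty)=0$. Sum the jumps of $P$ from the wall if $r\le T$, and from infinity otherwise. This gives $|P|\le C\hat F\langle T-r\rangle^{-2}$.

The quantity $M-rP$ equals $-b$ at the wall. It changes by $-hP_j$ across a cell, by $O(r|\sigma|)$ across a 1-wave, and by $O(|\sigma|)$ across a 3-wave. Summing, and using (7) for the last bound, we get
$$|P|\le\frac{C\hat F}{\langle T-r\rangle^2},\qquad Y\le C\hat F,\qquad |u|+|z|\le\frac{C\hat F}{T^2}\quad(r\le T/2).\tag{15}$$

We claim that
$$e^w\le CI^w+C\epsilon\Delta\Big(\hat D+\frac{\hat F+\epsilon}T\Big).\tag{16}$$
For $r_j\le T/2$, all acoustic weights are comparable to $T^2$. The computation using (8) and (13) applies with this extra factor, and gives $CI^w+C\epsilon\Delta\hat D$.

For $r_j>T/2$, use (8) for $e_{3j}$ and (10) for $e_{1j}$. Here $1\le\chi_3\le\chi_1\le Cr_j^2$. The interaction terms are thus bounded by $CI^w$. The terms $ha_jm_{ij}/r_j$ contribute at most $C\epsilon\Delta\hat D$. What remains is at most
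$$C\sum_{r_j>T/2}\Big(\frac{h(Y+\epsilon)m_{3j}}{r_j}+ha_jm_{2j}+h^2r_ja_j^2\Big).$$
By (15), $\sum_{r_j>T/2}ha_j\le C\hat F/T$. Since $r_ja_j\le C\epsilon$, the displayed sum is at most $C\epsilon h(\hat F+\epsilon)/T$. This proves (16).

Fix $K$ large enough for both cases. Lemma 2 and (16) give
$$\mathbb E[\hat F_{n+1}+\epsilon]\le\big(1+C\,\mathbb EX_n+C\epsilon\Delta/T_n\big)(\hat F_n+\epsilon).$$
Dividing by the product of the preceding factors produces a nonnegative supermartingale. Its initial value is at most $C_R\epsilon$. On the event (14), the product is at most $CT_n^{C\epsilon}$.

Set $\eta=1/15$ and require $C\epsilon_0\le\eta$. By the maximal inequality again, with probability at least $3/4$ we have both (14) and
$$\hat F_n\le C_R\,\epsilon\,T_n^\eta\qquad\text{whenever }hT_n\le\epsilon.\tag{17}$$

## 6. Proof of Theorem 1

Regard each triple $(f,g,g_0)$, including the entropy triple, as a function of $(r,W)$. Comparing (1) with (3) at $W_r=0$ gives the identity
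$$f_WG+\partial_rg+\tfrac2rg_0=0.$$
Fix a test function $\varphi$. Constants in the following consistency argument may depend on it.

Each fan solves the planar conservation laws and entropy inequality with its radius frozen. Unfreezing the radius changes $f$ and $g$ by functions with Lipschitz constant $O(h)$ in $W$. The fluxes of mass, energy and entropy vanish at the wall. Integrating by parts in each time strip shows that (2), evaluated on $W^h$, equals
$$\iint\varphi\,f_WG\,dr\,dt-\sum_nJ_n+O(h),$$
plus a nonnegative term in the entropy case. Here
$$J_n=\int\varphi(t_{n+1},r)\big\{f(r,W^h(t_{n+1},r))-f(r,W^h(t_{n+1}-,r))\big\}\,dr=O(h).$$

Let $v_j$ be the total absolute strength at nodes $j$ and $j+1$. Up to $O(h^2(v_j+h))$, the contribution of cell $j$ to $J_n$ is $\varphi(t_{n+1},r_j)$ times
$$\Big\{hf(r_j,\tilde W_j)-\int_{r_j}^{r_{j+1}}f(r_j,W^h(t_{n+1}-,r))\,dr\Big\}+hf_W(r_j,W_j)\big(\Delta G(r_j,W_j)+(0,\zeta_j,0)\big).$$
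The term in braces has mean zero. Waves from nodes below $j$ enter $\zeta_j$ with all their pieces, and waves from nodes above $j+1$ do not enter. So (5) gives $\mathbb E\zeta_j=O(hv_j)$. Consequently
$$\mathbb EJ_n=\int_{t_n}^{t_{n+1}}\!\!\int\varphi\,f_WG\,dr\,dt+O(h^2).$$

The stopped martingale $\sum(J_n-\mathbb EJ_n)$ has variance $O(h)$. Along $h=2^{-l}$ it therefore tends to zero almost surely. This holds simultaneously for countable dense families of admissible test functions.

The sequence $(\theta_n)$ is almost surely equidistributed. With probability at least $3/4$, (14) holds for infinitely many $l$, together with (17) in the compactly supported case. Fix one sequence $(\theta_n)$ with all these properties, and keep only those values of $h$.

By (14), the flows $U^h$ obtained by reading $W^h$ at the true radius satisfy $\|U^h(t)\|\le C\epsilon$. Their change in $L^1_{loc}$ between times $t$ and $t'$ is $O(|t-t'|+h)$. Helly's theorem gives a subsequence converging in $L^1_{loc}$ for every $t$.

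The limit is Lipschitz in time with values in $L^1_{loc}$, and is an entropy solution. Lower semicontinuity gives $\|U(t)\|\le C\epsilon$. ∎

## 7. Emergence of the N-wave

From now on the perturbation is compactly supported, and constants may depend on $R$. By (15) and (17), both the approximations and the limit satisfy
$$|P|\le\frac{C\epsilon(1+t)^\eta}{\langle r-t\rangle^2},\qquad |u-z|\le\frac{C\epsilon(1+t)^\eta}{r^2}.\tag{18}$$

At step $m$, let $\sigma_{3,i}$ be the strength of the 3-wave at node $i$. Define
$$B_j=-\sum_{i>j}\sigma_{3,i},\qquad \mathcal B_j^m=\big[\min(B_{j-1},B_j),\,B_j\big].$$
The 3-wave at node $j$ joins the *levels* $B_{j-1}$ and $B_j$, and we assign a state in it the level $k=B_j+P-P_j$. Thus $\mathcal B_j^m$ contains the cell value and all levels in a rarefaction at node $j$.

The difference $P_j-B_j$ is a sum of strengths of 1-waves to the right of $r_j$. Hence, for $t_m\ge1$,
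$$|P_j-B_j|\le\frac{Ct_m^\eta}{(t_m+r_j)^2},\qquad |k|\le\frac{Ct_m^\eta}{\langle r_j-t_m\rangle^2}\quad(k\in\mathcal B_j^m).\tag{19}$$
Also $|k|\le V\le\frac12$.

For $r\ge t_m/2$, estimates (7), (18) and (19) show that a state of level $k$ has characteristic speed
$$u+c=1+\frac{\kappa P}r+O(t_m^{\eta-2})=1+\frac{\kappa k}{t_m}+O(t_m^{\eta-2}).\tag{20}$$
Let $\omega_m$ be the sum of $|e_{3i}|$ over $r_i\ge t_m/2$ at step $m$. By (7), (8) and (14), for large $t_*$,
$$\sum_{t_m\ge t_*}\omega_m\le C\sum_{t_m\ge t_*}\Big(\frac{X_m}{t_m}+\frac h{t_m^2}\Big)\le\frac C{t_*}.\tag{21}$$

**Lemma 3 (one backward step).** Let $t_m$ be large, $r_j\ge\frac34t_m$ and $k\in\mathcal B_j^{m+1}$. There is $k'$ with $|k'-k|\le\omega_m$ for which one of the following holds:

- **(S)** $k'\in\mathcal B_j^m$ and $4\theta_m\ge1+\kappa k'/t_m-Ct_m^{\eta-2}$;
- **(M)** $k'\in\mathcal B_{j-1}^m$ and $4\theta_m\le1+\kappa k'/t_m+Ct_m^{\eta-2}$.

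*Proof.* Let $\tilde B_j$ be minus the sum of the strengths of the 3-pieces arriving at nodes above $j$. The new values of $B_{j-1},B_j$ differ from $\tilde B_{j-1},\tilde B_j$ by at most $\omega_m$. So we can choose $k'\in[\min(\tilde B_{j-1},\tilde B_j),\tilde B_j]$ within $\omega_m$ of $k$.

Consider the old 3-wave at node $j$. Its part from $B_{j-1}$ to $\tilde B_j$ stays, and has speed at most $4\theta_m$. Its part from $\tilde B_j$ to $B_j$ moves, and has speed at least $4\theta_m$. Regard a wave of zero strength as a shock. We use (20) in each of the following cases.

Suppose $k'=\tilde B_j$.

- If the wave is a shock that stays, then $k'=B_j$, and Lax's inequality gives (S).
- If it is a shock that moves, then $k'=B_{j-1}$, and Lax's inequality gives (M).
- If it is a rarefaction, then (M) holds when it moves entirely, and (S) holds otherwise.

Suppose instead that $\tilde B_{j-1}\le k'<\tilde B_j$. If $k'\ge B_{j-1}$, then $k'$ lies in a staying rarefaction piece at node $j$, and (S) holds. Otherwise it lies in a moving rarefaction piece from node $j-1$, and (M) holds. ∎

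**Lemma 4.** Let $t$ be large and $t_n\le t<t_{n+1}$. Let $h$ in our sequence be sufficiently small, depending on $t$. For all $j$ and $k\in\mathcal B_j^n$, with $x=r_j-t$,
$$|k|\,\langle x-\tau k\rangle^2\le C(\tau+|x|)^{1/5},\tag{22}$$
where $C$ is independent of $t$.

*Proof.* Put $y=\tau+|x|$ and $t_*=y^2$. If $t_*\ge t$, then $|x|\ge\tau$, and (22) follows from (19). If $|k|\le C_1/t_*$ for a fixed constant $C_1$, the left side of (22) is bounded. So assume $t_*<t$ and $|k|>C_1/t_*$, with $C_1$ large.

Iterate Lemma 3 back to the first time step at or after $t_*$. By (21), the levels stay within $C/t_*\le|k|/2$ of $k$. Then (19) gives $\langle r-t_m\rangle^2\le Ct_m^{1+\eta}$ along the path. Since $t_*\ge\tau^2$ is large, the path stays in $r\ge\frac34t_m$, which justifies the iteration.

Define
$$\lambda^\pm(s)=1+\frac{\kappa k}s\pm C\Big(\frac1{t_*s}+s^{\eta-2}\Big).$$
In forward time, the path moves by $h$ whenever $4\theta_m<\lambda^-(t_m)$, and stays whenever $4\theta_m>\lambda^+(t_m)$. As in Liu [16], equidistribution gives
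$$h\,\#\{m:\ t_*\le t_m<t,\ 4\theta_m<\lambda^\pm(t_m)\}=\int_{t_*}^t\lambda^\pm(s)\,ds+o(1)\qquad(h\to0).$$
For fixed $t$ this is uniform in $k$ and $t_*$, because the functions $\lambda^\pm$ are uniformly Lipschitz.

If the path starts at $r=t_*+x_*$, it follows that
$$x-x_*=k(\tau-\kappa\log t_*)+O(1)=\tau k+O(\log y).$$
At its starting point, (19) gives $|k|\le Ct_*^\eta\langle x_*\rangle^{-2}$. Therefore
$$|k|\langle x-\tau k\rangle^2\le Cy^{2\eta}\log^2y\le Cy^{1/5}.\qquad∎$$

**Proposition 5.** For every large $t$ there are $x_-\le-\tau^{2/5}$ and $x_+\ge\tau^{2/5}$, with $|x_\pm|\le\tau$, such that for almost every $x$,
$$\begin{aligned}|P(t,t+x)-x/\tau|&\le C\tau^{-3/5}&&\text{if }x_-<x<x_+,\\ |P(t,t+x)|&\le C(\tau+|x|)^{1/5}x^{-2}&&\text{otherwise.}\end{aligned}\tag{23}$$

*Proof.* Let $\delta=C_2\tau^{-3/5}$, with $C_2\ge1$ large. For $|x|\le\tau$, (22) gives $|k|\,|k-x/\tau|^2\le C\tau^{-9/5}$. For $|x|\ge\tau$, we have $|x-\tau k|\ge|x|/2$, and so $|k|\le\delta$. In all cases,
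$$\min\big(|k|,\,|k-x/\tau|\big)\le\delta\qquad(k\in\mathcal B_j^n).\tag{24}$$

Let $x_+^h$ be the position $r_j-t$ of the first cell with $r_j-t\ge4\tau\delta$ and $|B_j|\le\delta$. Every later cell also has $|B_j|\le\delta$. Otherwise the first exception would have $B_{j-1}\le\delta$ and $B_j\ge3\delta$. Then $2\delta\in\mathcal B_j^n$, contradicting (24).

Likewise, let $x_-^h$ be the position of the last cell with $r_j-t\le-4\tau\delta$ and $|B_j|\le\delta$. Every earlier cell has $|B_j|\le\delta$, since otherwise some $\mathcal B_j^n$ in that region would contain $-2\delta$.

Between these two cells, (24) gives $|B_j-x/\tau|\le5\delta$. Outside them, $|x-\tau B_j|\ge|x|/2$, so (22) gives the second bound in (23) for $B_j$.

By (19), the same bounds hold for $P_j$. Finally, $|x_\pm^h|\le\tau+h$, so for this fixed $t$ we can pass to a subsequence along which $x_\pm^h$ converge. ∎

## 8. Proof of Theorem 2

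It remains to locate $x_\pm$. We do this by computing the areas of the two lobes of the N-wave from the exact balance laws.

**Support.** Let
$$\mathcal E=E-\frac{\rho(1+2S)}{\gamma-1}+\frac1\gamma,\qquad \mathcal Q=u(\mathcal E+\tilde p).$$
The conservation laws and the entropy inequality give $(r^2\mathcal E)_t+(r^2\mathcal Q)_r\le0$, with no flux through the wall.

Since $e^{-2S}(1+2S)\le1$, we have $\rho(1+2S)\le(\gamma p)^{1/\gamma}$. Taylor expansion then gives
$$\mathcal E\ge\tfrac12(1-C\epsilon/r)(u^2+\tilde p^2),$$
with $C$ depending only on $\gamma$. Hence $|\mathcal Q|\le(1+1/r)\mathcal E$.

Integrate the inequality over the region to the right of the curve $r=R+t+\log(1+t)$, whose speed is at least $1+1/r$. Then integrate it over all $r>1$. We obtain
$$u=\tilde p=0\ \text{ for }r>R+t+\log(1+t),\qquad \int r^2(u^2+\tilde p^2)\,dr\le C.\tag{25}$$

**The total area tends to zero.** This is Landau's argument. Put
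$$q=\tilde p+\mu\rho u^2,\qquad J=u(\gamma p+\mu\rho u^2).$$
The energy equation is $q_t+J_r+2J/r=0$, so $\int r^2q\,dr$ is constant. Since $r^2q=rP+O(r^2(u^2+\tilde p^2))$, (25) shows that $\int rP\,dr$ is bounded. By (18) and (25), $\int|r-t||P|\,dr\le Ct^\eta\log t$ for large $t$. Thus
$$\int_1^\infty P\,dr=O(t^{-1/2}).\tag{26}$$

**The area of the front lobe converges.** Define the locally Lipschitz function
$$\Psi(t,r)=\frac12\int_r^\infty\big(s\,q(t,s)+r\,(\rho u)(t,s)\big)\,ds .$$
The energy and momentum equations give, almost everywhere,
$$2(\partial_t+\partial_r)\Psi=r\big(J-\rho u+(1-\mu)\rho u^2\big)-\int_r^\infty\Big(J-\rho u+\frac{2r}s\rho u^2\Big)ds .$$
We have $\gamma p-\rho=2\mu z+O(\epsilon/r^2)$, so $J-\rho u=2\mu uz+O(\epsilon^2/r^3)$. Using (18) and $|u|+|z|\le C\epsilon/r$, we find
$$(\partial_t+\partial_r)\Psi=\frac{\kappa P^2}{2r}+O\Big(\frac{\epsilon^2(1+t)^\eta}{r^2}\Big).\tag{27}$$

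For almost every fixed $x\ge1$, we may integrate (27) along the ray $r=t+x$. On this ray, (23) gives $P=O(\tau^{-3/5})$ for large $t$, and $\kappa\,dt/r\le d\tau$. Therefore
$$\Psi(t,t+x)=L+O(\tau^{-1/5})$$
for some number $L$. Since the main term in (27) is nonnegative,
$$L\ge\Psi(0,x)-C_R\epsilon^2.\tag{28}$$

By (25), the integral defining $\Psi(t,t+x)$ extends over an interval of length $O(\log t)$. On that interval, (18) gives $\frac12(sq+r\rho u)=P+O(t^{\eta-1})$. Together with (26), this yields
$$\int_t^\infty P\,dr=L+O(\tau^{-1/5}),\qquad \int_1^tP\,dr=-L+O(\tau^{-1/5}).\tag{29}$$
In particular, $L$ does not depend on $x$.

**Proof of (a).** Integrate (23) on each side of $x=0$, and use $|x_\pm|\ge\tau^{2/5}$. Comparison with (29) gives
$$\frac{x_\pm^2}{2\tau}=L+O\big(|x_\pm|\tau^{-3/5}\big).$$
So $\xi_\pm=|x_\pm|/\sqrt\tau$ satisfies $\xi_\pm^2=2L+O(\xi_\pm\tau^{-1/10})$. It follows that $\xi_\pm$ is bounded and $L\ge0$. With $A=\sqrt{2L}$,
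$$|\xi_\pm-A|\le\frac{|\xi_\pm^2-A^2|}{\xi_\pm}=O(\tau^{-1/10}).$$
This is (a), with $r_\pm=t+x_\pm$.

**Proof of (b).** For $r\ge t/2$, (18) shows that both $u$ and $\tilde p$ equal $P/t+O(t^{\eta-2})$. For $r\le t/2$, both are $O(t^{\eta-2})$ by (15) and (17). Both right sides in (23) are $O(\tau^{-3/5})$, so (b) follows.

**Proof of (c).** Let $A>0$. Since $U(t)$ has one-sided limits, (a) and (b) give the stated jumps at $r_\pm(t)$ and the bound on all other jumps.

If $t$ is large and $t'$ is near $t$, they also give $|u(t)-u(t')|\ge A/(2t\sqrt\tau)$ between $r_+(t)$ and $r_+(t')$. Lipschitz continuity in $L^1_{loc}$ therefore makes $r_+$ locally Lipschitz. The same argument applies to $r_-$. The pressure of an entropy solution jumps across these curves, so they are shocks.

**Proof of (d).** For $1\le x\le R$,
$$2\Psi(0,x)=\int_x^R(r\tilde p^\circ+xu^\circ)\,dr+O_R(\epsilon^2).$$
Insert this in (28), which extends to every such $x$ by continuity. ∎
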